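# Fano manifolds homeomorphic to Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a Fano manifold homeomorphic to the Grassmannian $\mathrm{Gr}(k,n)$ is isomorphic to it whenever $k\le n/(17\log_2^2n)$. As an application, we extend the Hirzebruch–Kodaira theorem to these Grassmannians.

## 1. Introduction

A compact Kähler manifold homeomorphic to $\mathbb P^n$ is isomorphic to $\mathbb P^n$, by Hirzebruch–Kodaira [HK] and Yau [Ya]. Brieskorn [Br] proved the same for quadrics of dimension at least three, with the possible exception of even-dimensional manifolds with ample canonical bundle. The corresponding problem for Grassmannians has remained open.

Hwang and Mok [HM] showed that Grassmannians are rigid under Kähler deformation, and Watanabe [Wa] recently characterized complete flag manifolds among Fano manifolds by their homotopy type. These arguments rely, respectively, on a nearby homogeneous fiber and on many extremal contractions. We know of no published topological characterization of $\mathrm{Gr}(k,n)$ with $3\le k\le n-3$.

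In this paper we solve the problem for Fano manifolds in a range which is linear up to logarithms, namely $n\ge 17k\log_2^2n$ (Theorem 3.2). The remaining values of $k$ are not settled here. For Kähler manifolds we obtain the exact analogue of Brieskorn's statement (Theorem 5.1).

Riemann–Roch gives our manifold $X$ at least $n^2-1$ vector fields. Nothing prevents them, a priori, from generating a unipotent group, and the variety of minimal rational tangents might be singular, reducible or degenerate. The main point is to show that so many vector fields still force the variety of lines through a point to contain lines of large anticanonical degree. A $p$-adic study of the Pontryagin classes then produces large linear spaces in $X$. From them we build a manifold with two projective bundle structures, which is homogeneous by a theorem of Occhetta, Romano and Solá Conde [ORS].

Two further ideas are borrowed. Using point descendants to force nonvanishing in quantum cohomology is the method of [OAI]. The concentration and doubling arguments in Proposition 4.2 are adapted from algebraic complexity theory [ASS, AGKS, FGS].

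**Outline:** Section 2 collects background on families of lines, the results we quote, and a concentration lemma. Section 3 states the Main Theorem and draws the first consequences of its hypotheses. The proof occupies Section 4, and Section 5 deals with Kähler manifolds.

## 2. Preliminaries

We work over $\mathbb C$. Projective bundles $\mathbb P(\mathcal E)$ are taken in Grothendieck's sense. On even cohomology, a bar denotes multiplication by $(-1)^i$ on $H^{2i}$.

### 2.1. Families of lines

Let $Z$ be a projective manifold with an ample line bundle. A *line* is a rational curve of degree one, and its *length* is its anticanonical degree. By bend-and-break, the length is at most $\dim Z+1$.

Let $M$ be a component of $\mathrm{RatCurves}^n(Z)$ parametrizing lines that cover $Z$. It is proper, with universal family $U\to M$ and evaluation $\mathrm{ev}:U\to Z$. The cotangent line $\psi$ at the marked point is ample on each fiber of $\mathrm{ev}$, where it is numerically proportional to the Chow polarization.

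For $z$ in a dense open set $Z^\circ$, all curves of $M$ through $z$ are free. Then $H_z=\mathrm{ev}^{-1}(z)$ is smooth, possibly disconnected, of dimension equal to the length minus two. By [Ke] we may assume that the tangent map $\tau:H_z\to\mathbb P(\Omega_{Z,z})$ is a finite morphism, with $\tau^*\mathcal O(1)=\psi$.

A subvariety is *saturated* if it contains all curves of $M$ through its general point. The next lemma is standard.

**Lemma 2.1.** *If $\rho_Z=1$, the only saturated subvariety through a very general point is $Z$.*

*Proof.* Otherwise proper saturated subvarieties move in a covering family, and a subfamily sweeps out a saturated divisor. This divisor is ample, so it meets a general curve of $M$. They meet at a general point of the divisor, because a general free curve avoids any given set of codimension two. The divisor then contains the general curve, which is absurd. ∎

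Let $H$ be a component of $H_z$, $z\in Z^\circ$. Let $\pi:\Pi\to H$ be the universal line, $\Sigma$ its section contracted to $z$, and $\zeta=\Sigma+\pi^*\psi$. The pullback to $\Pi$ of a class $\gamma\in H^{>0}(Z)$ vanishes on $\Sigma$, so it equals $\zeta\cdot\pi^*R(\gamma)$ for a unique class $R(\gamma)$.

A $C^\infty$ section of $\pi$ disjoint from $\Sigma$ gives a continuous map $H\to Z$. We denote pullback along this map by $\flat$. Then $\gamma^\flat=\psi R(\gamma)$, and the polarization pulls back to $\psi$. The following is a form of a formula in [AC].

**Lemma 2.2.** $\ \mathrm{ch}(T_Z)^\flat=\dim Z+(1-e^{-\psi})(\mathrm{ch}(T_H)+1+e^\psi)$.

*Proof.* On $\Pi$ write $\mathrm{ch}(T_Z)=\dim Z+(e^\zeta-1)\pi^*t$. In K-theory, $T_H=\pi_!(T_Z(-\Sigma))-\pi_!(T_\pi(-\Sigma))$. Since $\pi_!\mathcal O(-\Sigma)=0$, we get $\mathrm{ch}(T_H)=te^\psi-1-e^\psi$. Now restrict to the $C^\infty$ section. ∎

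### 2.2. Projective spaces and projective bundles

We will use the following results.

* **(F1)** [AD, Prop. 4.10] Consider a projective equidimensional surjection of normal varieties with a relatively ample line bundle. If its general polarized fiber is $(\mathbb P^d,\mathcal O(1))$, then it is the projectivization of a vector bundle.
* **(F2)** [Fu, Thm. 2.2] Let $a$ be an ample line bundle on a normal projective variety $B$ of dimension $d$. If $H^0(K_B+ta)=0$ for $1\le t\le d$, then $(B,a)\simeq(\mathbb P^d,\mathcal O(1))$.
* **(F3)** [Wi] A Fano manifold of dimension $d$ and index greater than $d/2+1$ has Picard number one.
* **(F4)** [Oc] Suppose a projective manifold of dimension $d+d'$ has numerically independent unsplit covering families of rational curves of anticanonical degrees $d+1$ and $d'+1$. Then it is $\mathbb P^d\times\mathbb P^{d'}$.
* **(F5)** [La] If $Y\subset\mathbb P^r$ is smooth and connected of dimension $d$, then $\pi_i(\mathbb P^r,Y)=0$ for $i\le 2d-r+1$.

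Two projective bundle structures on a manifold are *mutually uniform* if the pullback of each to a line in a fiber of the other does not depend on the line.

**Theorem 2.3** ([ORS, Main Theorem]). *A projective manifold of Picard number two with two mutually uniform projective bundle structures is rational homogeneous.*

### 2.3. Concentration

The next lemma is the cone-closed basis argument of [FGS].

**Lemma 2.4.** *Let $g$ be a holomorphic map from a polydisc to a vector space $E$ of dimension less than $2^{b+1}$, whose values span $E$. If $t^0$ is general, then $E$ is spanned by the values of $g$ at points differing from $t^0$ in at most $b$ coordinates.*

*Proof.* Order the multi-indices degree-lexicographically. Call $\alpha$ essential if $\partial^\alpha g$ is not a combination of earlier derivatives with meromorphic coefficients. The essential derivatives form a basis of $E$ at a general point.

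Differentiating a relation shows that if $\alpha$ is essential, so is every $\beta\le\alpha$ (componentwise). Hence an essential $\alpha$ involves at most $b$ variables. Finally, $\partial^\alpha g(t^0)$ lies in the span of the values obtained by changing only those variables. ∎

## 3. Setup

The case $k=1$ being classical, we make the following assumption.

**Assumption 3.1.** We have $2\le k<n$ and $n\ge17k\ell^2$, where $\ell=\log_2n$. In particular $\ell>12$ and $n>2000k$. We set $m=n-k$, $N=km$ and $n'=n-2k+2$.

**Theorem 3.2 (Main Theorem).** *Under Assumption 3.1, every Fano manifold homeomorphic to $\mathrm{Gr}(k,n)$ is isomorphic to $\mathrm{Gr}(k,n)$.*

For the moment, let $X$ be any compact Kähler manifold homeomorphic to $\mathrm{Gr}(k,n)$. It is projective, since $b_2=1$. Let $E$ be the topological bundle on $X$ corresponding to the dual of the tautological bundle. Composing with complex conjugation if necessary, we may assume that $h=c_1(E)$ is ample. The homeomorphism then preserves the orientation.

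Let $\sigma_j$ be the component of degree $j$ of $c(E^\vee)^{-1}$, viewed as a polynomial in the $c_i=c_i(E)$. Then
$$H^*(X,\mathbb Q)=\mathbb Q[c_1,\dots,c_k]/(\sigma_{m+1},\dots,\sigma_n).\tag{1}$$
Put $s=\mathrm{ch}(E)$. Novikov's theorem on the invariance of rational Pontryagin classes gives
$$\mathrm{ch}(T_X)+\overline{\mathrm{ch}(T_X)}=n(s+\bar s)-2s\bar s.\tag{2}$$

**Lemma 3.3.** *Either $-K_X=nh$ and $\dim\mathrm{Aut}(X)\ge n^2-1$, or $N$ is even and $K_X=nh$.*

*Proof.* By [Ho], a graded automorphism of the ring (1) that fixes $h$ is the identity, as $n\ne2k$. The Hodge group of $X$ is a connected $\mathbb Q$-group of such automorphisms, with Zariski dense rational points. So it is trivial, and all classes have type $(p,p)$. Thus $\chi(\mathcal O_X)=1$ and $\chi(\Omega_X)=-1$.

By the invariance of $w_2$, we can write $c_1(X)=(n+2t)h$ with $t\in\mathbb Z$. Since $\mathrm{td}=e^{c_1/2}\hat A$, we have
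$$1=\chi(\mathrm{Gr}(k,n),\mathcal O(t))=\prod_{i\le k,\ j\le m}\frac{t+i+j-1}{i+j-1}.$$
Hence $t=0$, or $t=-n$ and $N$ is even.

If $t=0$, then (2) shows that $\chi(T_X)+\chi(\Omega_X)$ has the same value as on the Grassmannian. So $\chi(T_X)=n^2-1$. Nakano vanishing gives $H^i(T_X)=0$ for $i\ge2$, whence $h^0(T_X)\ge n^2-1$. ∎

## 4. Proof of the Main Theorem

In this section $X$ is Fano. We first prove some preliminary results.

### 4.1. Some preliminary results

**Proposition 4.1.** *The manifold $X$ is covered by lines.*

*Proof.* Let $x$ be a very general point, and let $\star$ be the small quantum product, whose parameter $q$ has degree $n$. We first show that $h\star$ is not nilpotent, by estimating $g_d=\langle\tau_{nd-2}\,\mathrm{pt}\rangle_{0,1,d}$.

Embed $X$ by a multiple $\mu h$, with $x=(1:0:\dots:0)$. Take a one-pointed stable map of degree $d$ sending the marking to $x$. Choose a coordinate on the marked component, with the marking at infinity. Contracting the other components to base points [Gi] yields polynomials $f_0,f_1,\dots$, where $f_0$ is monic of degree $\mu d$ and the others have smaller degree.

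Translate the coordinate so that the second coefficient of $f_0$ vanishes. The remaining coefficients are then sections of powers $\psi^j$ with $1\le j\le\mu d$. By stability they have no common zero, so they define a morphism to a weighted projective stack.

Maps with irreducible domain are free. They form a smooth stack of the expected dimension $nd-2$, which maps birationally onto its image. Maps whose marked component has degree $d'<d$ have an image of dimension at most $nd'+(d-d')-2<nd-2$, so they do not contribute to $g_d$.

Thus $g_d$ is the weighted degree of a cone of dimension $nd-1$, which is nonempty for infinitely many $d$. Choosing $nd-1$ algebraically independent coordinates on it gives $g_d\ge(\mu d)^{-nd}$ for these $d$. Hence $G(t)=1+\sum g_dt^{nd}$ is not of exponential type zero.

On the other hand, by the quantum differential equation [CK, §10.2], $t^NG(t)$ is a coordinate of an entire solution of
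$$ty'=(\Delta+nt\,h\star_{q=1})y,$$
where $\Delta$ is the grading operator. A nilpotent operator has arbitrarily small norm for a suitable norm on the space. So if $h\star$ were nilpotent, $G$ would have exponential type zero.

Now evaluate the polynomials $\sigma_j$ with the quantum product. For degree reasons, $\sigma_j^\star=0$ for $m<j<n$, and $\sigma_n^\star=cq$ for some $c\in\mathbb Q$. If $c=0$, the ring (1) maps to the quantum ring and $h\star$ is nilpotent. Thus $c\ne0$.

If no line passed through $x$, we would have $c_i\star\mathrm{pt}\equiv0\pmod{q^2}$ for every $i$. Then $cq\cdot\mathrm{pt}=\sigma_n^\star\star\mathrm{pt}\equiv0\pmod{q^2}$, a contradiction. ∎

Fix a covering family $M$ of lines. Every component $H$ of $H_x$, $x\in X^\circ$, has dimension $n-2$ and is polarized by $L=\psi$. Set $a=R(c_2)\in H^2(H,\mathbb Z)$. By (2), $\mathrm{ch}_2(T_X)=(n-2k)(h^2/2-c_2)+h^2$, so Lemma 2.2 gives
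$$K_H+mL\equiv(n-2k)a.\tag{3}$$
Lines of $H$ have length at most $n-1$, so $a$ is nonnegative on them. We call a line of $H$ *long* if $a$ has degree zero on it. Long lines have length $m$, and all other lines have length at most $k$.

Put $b=\lfloor4\ell\rfloor$.

**Proposition 4.2.** *Assume that no $H_x$, $x\in X^\circ$, contains a free long line. Let $A\subset\mathrm{Aut}(X)$ be a commutative unipotent group with $\dim A\le n^2/2$. Then the stabilizer in $A$ of a general point $x$ and $b+1$ general covectors at $x$ is trivial.*

*Proof.* Let $\mathfrak a=\mathrm{Lie}(A)$. Fix a subspace $V\subset\mathfrak a$ complementary to the isotropy algebra $\mathfrak a_x$ of a very general point $x$, and identify $V$ with $\mathfrak a\cdot x\subset T_xX$.

Each $\xi\in\mathfrak a$ defines an $A$-invariant rational map $f_\xi:X\dashrightarrow V$ by the condition $\xi-f_\xi(y)\in\mathfrak a_y$. For $\xi\in\mathfrak a_x$, the linear part of $\xi$ at $x$ is $df_\xi:T_xX\to V$. It vanishes on $V$, so $\exp(t\xi)$ acts on $T_xX$ as $1+t\,df_\xi$.

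For a vector $v$ tangent to a line of $M$ at $x$, put
$$W(v)=\{df_\xi(v):\xi\in\mathfrak a_x\}\subset V.$$
Choose a dense open subset of $H_x$ on which $\tau$ is an immersion and $\dim W$ is locally constant, and which meets only free lines of $H_x$. Let $C$ be the punctured cone over it, immersed in $T_xX$. The derivative of the subbundle $W\subset V\otimes\mathcal O_C$ at $v$ is a bilinear map
$$\Gamma:T_vC\times W(v)\to V/W(v).$$

*Step 1: We have $\dim W(v)\le k-1$, and $\Gamma(\cdot,w)$ has rank at least $n-k-1$ for every nonzero $w\in W(v)$.*

Let $z\in H_x$ lie under $v$, and write $w=df_\xi(v)$. The orbit $\exp(t\xi)z$ is mapped by $\tau$ to $[v+tw]$. So its closure $\lambda$ is a free line of $H_x$, of length at most $k$.

We identify its point at infinity. Parametrize the line $z$ of $X$ near $x$ by $y(\sigma)$, with $y(0)=x$ and $y'(0)=v$. As $t\to\infty$,
$$\exp(t\xi)\,y(\sigma/t)=\exp\big(tf_\xi(y(\sigma/t))\big)\,y(\sigma/t)\longrightarrow\exp(\sigma w)x.$$
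Hence the point at infinity of $\lambda$ is the line of $X$ parametrized by $\sigma\mapsto\exp(\sigma w)x$.

Suppose that $\Gamma(u,w)=0$. Choose a curve $v(\epsilon)$ in $C$ with derivative $u$, and a curve $\xi(\epsilon)$ in $\mathfrak a_x$, such that $w(\epsilon)=df_{\xi(\epsilon)}(v(\epsilon))$ satisfies $w'(0)=0$. The parametrized lines $\exp(\sigma w(\epsilon))x$ form a curve in $\mathrm{Hom}(\mathbb P^1,X)$ with zero derivative at $\epsilon=0$.

The corresponding deformation of $\lambda$ is therefore a section of $T_{H_x}|_\lambda$ which vanishes at infinity, and whose value at $z$ is the image of $u$. So this image lies in the positive part of $T_{H_x}|_\lambda$, which has rank at most $k-1$. This gives the bound on the rank of $\Gamma(\cdot,w)$.

Finally, $W$ is constant along the orbit $v+W(v)$, so $W(v)\subset\ker\Gamma(\cdot,w)$. As $v\notin W(v)$, it follows that $\dim W(v)\le k-1$.

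*Step 2: Zero loci of covectors.*

For $I=(\eta_1,\dots,\eta_r)\in(V^\vee)^r$, let $Z_I\subset C$ be the locus where all the $\eta_i$ vanish on $W$. The incidence variety $\{(v,I):v\in Z_I\}$ is a vector bundle over each component of $C$. Its projection to $(V^\vee)^r$ is submersive at $(v,I)$ unless
$$\sum_i\eta_i\Gamma(\cdot,w_i)=0\quad\text{for some }0\ne(w_i)\in W(v)^r.$$
By Step 1, a fixed $(w_i)$ imposes at least $n-k-1$ conditions on $I$. So if $r(k-1)\le n-k-1$, every component of the incidence variety dominates $(V^\vee)^r$.

In particular, by generic smoothness, a general $\eta\in V^\vee$ satisfies
$$\eta\,\Gamma(\cdot,w)\ne0\quad\text{for all }v\in Z_\eta\text{ and }0\ne w\in W(v).\tag{4}$$

*Step 3: A filtration of $\mathfrak a$.*

Let $\mathcal D\subset T_X$ be the distribution spanned by the tangents to the lines of $M$. For general $y$, let $\mathfrak a^j_y$ consist of those $\xi$ with $(v_1\cdots v_if_\xi)(y)=0$ for all $0\le i<j$ and all local sections $v_1,\dots,v_i$ of $\mathcal D$. For such $\xi$, the $j$-fold derivatives at $y$ define a multilinear map on $\mathcal D_y$.

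Let $\xi(y)$ be a local section of $\mathfrak a^j$. Differentiating its defining equations along $v\in\mathcal D$ shows that its derivative lies in $\mathfrak a^{j-1}$. It also shows that the multilinear map of this derivative is minus the contraction by $v$, in the first slot, of the multilinear map of $\xi$.

If $\mathfrak a^j=\mathfrak a^{j+1}$ generically, this subspace is therefore constant along lines. By Lemma 2.1 it is constant, so its elements vanish everywhere and it is zero. The filtration thus reaches zero in at most $\dim A$ steps.

Contraction defines operators $\partial_v$ of degree $-1$ on $\mathrm{gr}=\bigoplus_j\mathfrak a^j_x/\mathfrak a_x^{j+1}$. Here $\mathrm{gr}_0=V$, and
$$(v_1\cdots v_jf_\xi)(x)=\partial_{v_j}\cdots\partial_{v_1}\xi\qquad(\xi\in\mathfrak a^j_x).$$
For $v\in C$ we have $\partial_v(\mathrm{gr}_1)=W(v)$.

*Step 4: Let $\eta$ be general, and let $\xi\in\mathfrak a_x^j$, $j\ge1$, satisfy $\eta\circ df_\xi=0$ at $x$. Then $\partial_{v_j}\cdots\partial_{v_1}\xi=0$ for all $v_1,\dots,v_j\in Z_\eta$.*

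Take $u\in\mathcal D_x$, and extend $u$ and the $v_i$ to sections of $\mathcal D$. The vector field $[v_1,[v_2,\dots,[v_{j-1},u]\dots]]$ annihilates $\eta f_\xi$ at $x$. Expand it as a sum of words.

A word ending in some $v_i$ sends $f_\xi$ into $W(v_i)$, on which $\eta$ vanishes. The only word ending in $u$ is $v_1\cdots v_{j-1}u$. Hence the element $\varphi=\partial_{v_{j-1}}\cdots\partial_{v_1}\xi$ of $\mathrm{gr}_1\subset\mathrm{Hom}(\mathcal D_x,V)$ satisfies $\eta\varphi=0$.

Now $\varphi$ defines a section of $W$ over $C$. Differentiating it at $v_j$ gives $\eta\,\Gamma(\cdot,\varphi(v_j))=0$, so $\varphi(v_j)=0$ by (4).

*Step 5: Doubling.*

Let $E_j\subset\mathrm{End}(\mathrm{gr})$ be the span of the products of $j$ operators $\partial_v$ with $v\in C$. Then $\dim E_j\le n^4/4<2^{b+1}$. Let $E_j(I)$ be the span of those products in which every $v$ lies in $Z_I$. Over a dense open subset of $(V^\vee)^r$, the $E_j(I)$ form a subbundle.

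Let $P(j,r)$ be the statement that the fibers of this subbundle span $E_j$. It implies $P(j,r')$ for $r'\le r$. By Step 2, $P(1,r)$ holds when $r(k-1)\le n-k-1$.

Assume $P(j,r)$ with $r>b$. Apply Lemma 2.4 to $\sum u_ie_i(I)$, where $(e_i)$ is a local frame and the $u_i$ are additional variables. If $J$ and $I$ share a subtuple $I'$, then $E_j(J)\subset E_j(I')$. Thus for general $I$,
$$E_j=\sum_{I'\subset I,\ |I'|=r-b}E_j(I').\tag{5}$$
If $P(j',r)$ also holds, then $E_{j+j'}$ is spanned by the spaces $E_{j'}(I)E_j$ with $I$ general. By (5), these lie in $\sum E_{j+j'}(I')$. So $P(j+j',r-b)$ holds.

Start from $r=b+1+b\lfloor2\ell\rfloor\le8\ell^2+4\ell+1$, which is admissible by Assumption 3.1. Every $j\le n^2/2$ is reached after at most $\lfloor2\ell\rfloor$ doublings, so $P(j,b+1)$ holds for all these $j$. By (5), general covectors $\eta_0,\dots,\eta_b$ satisfy $E_j=\sum_iE_j(\eta_i)$.

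By Step 4, an element of $\mathfrak a^j_x$, $j\geq 1$, which stabilizes these covectors lies in $\mathfrak a^{j+1}_x$. By Step 3 it is zero. ∎

**Corollary 4.3.** *Some $H_x$, $x\in X^\circ$, contains a free long line.*

*Proof.* Suppose not. The group $\mathrm{Aut}(X)$ is linear algebraic, of rank at most $N$. Its maximal unipotent subgroups therefore have dimension at least $(n^2-1-N)/2\ge nm/2$.

Choose a unipotent subgroup of dimension $d=\lceil nm/2\rceil\le n^2/2$. Its derived length is at most $1+\log_2d\le2\ell$. Apply Proposition 4.2 to its last nontrivial derived subgroup. The stabilizer of the point and the covectors has codimension at most $(b+2)N$ and smaller derived length. Repeating this, we get
$$nm/2\le2\ell(4\ell+2)km.$$
Hence $n\le k(16\ell^2+8\ell)<17k\ell^2$, a contradiction. ∎

The next lemma will let us solve equation (2).

**Lemma 4.4.** *Let $d=\lfloor n/2\rfloor-k$, let $\theta$ be the hyperplane class of $\mathbb P^d$, and put $D=e^\theta+e^{-\theta}-2$. Let $E',F$ be complex topological bundles on $\mathbb P^d$ of ranks $k$ and $k-1$, with Chern characters $s$ and $\nu$. Suppose that $c_1(E')=\theta$ and*
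$$n(s+\bar s-D)-2N=2s\bar s-D(\nu+\bar\nu).\tag{6}$$
*Then $c(E')=1+\theta$ and $c(F)=1$.*

*Proof.* The interval $(n/10,n/5]$ contains at least two primes, and at most one of them divides $n-2k$. Choose one, $p$, which does not. Then $2p+k\le d$, $p>6k$ and $p^2>7kn$. Write the Chern roots of $E'$ and $F$ as $\alpha_i\theta$ and $\beta_j\theta$, with $\alpha_i,\beta_j$ in the ring of integers $O$ of $\overline{\mathbb Q}_p$.

We first determine the roots modulo the maximal ideal. Since $s\in\mathbb Z[e^\theta-1]$, the sum $\sum f(\alpha_i)$ is an integer for every integer-valued polynomial $f$ of degree at most $d$. These are Schwarzenberger's conditions. With $\varpi(T)=T(T-1)\cdots(T-p+1)$, they give
$$\sum_i\varpi(\alpha_i)^jg(\alpha_i)\in p^jO\qquad(j=1,2;\ g\in O[T]),$$
because $g$ may be reduced modulo $\prod(T-\alpha_i)$.

By the Chinese remainder theorem, we may restrict this sum to one residue class. A class contains fewer than $p$ roots, so the case $j=1$ shows that each class containing a root is represented by an integer $c$. On that class, $\varpi$ is $T-c$ times a unit. Therefore
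$$\sum_{\alpha_i\equiv c}(\alpha_i-c)^j\in p^{\min(j,2)}O\qquad(j\ge0).\tag{7}$$
The same holds for the $\beta_j$. By the binomial formula, property (7) is preserved by negation, by adding integers, and by passing to all pairwise differences.

Write the difference of the two sides of (6) as $\sum\mu_\gamma e^{\gamma\theta}$. Then $\sum|\mu_\gamma|\le7kn$, and $\sum\mu_\gamma f(\gamma)=0$ whenever $\deg f\le d$. Take $f\in\mathbb Z_p[T]$ of degree less than $2p$, congruent to $1$ modulo $T^2$ and to $0$ modulo $(T-c)^2$ for $0<c<p$. By (7), the integer $\sum_{\gamma\equiv0}\mu_\gamma$ is divisible by $p^2$. Hence it is zero.

Let $m_c$ and $\nu_c$ count the $\alpha_i$ and the $\beta_j$ congruent to $c$, and put $t=k-m_0$. We have shown that
$$n(1-t)=\sum_cm_c^2-k^2+2\nu_0-\nu_1-\nu_{-1}.$$
The right side lies between $-k(2t+1)$ and $2k$. This forces $t=1$, and then $\nu_0=k-1$. As $\sum\alpha_i=1$, we may assume that $\alpha_1\equiv1$ and that all other roots are congruent to zero.

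It remains to lift these congruences to equalities. The polynomials $\prod_{i\ge2}(T-\alpha_i)$ and $\prod_j(T^2-\beta_j^2)$ lie in $\mathbb Z_p[T]$. Suppose that they are not both powers of $T$, and let $v\ge1$ be the least valuation of their non-leading coefficients. Modulo $(p^{v+1},\theta^p)$, Newton's identities give
$$s\equiv e^\theta+k-1+p^v(c\theta e^\theta+P),\qquad \nu+\bar\nu\equiv2(k-1)+p^vQ.$$
Here $P,Q\in\mathbb F_p[\theta]$ have degree at most $2k-2$ and are not both zero, $Q$ is even, and $P'(0)=-c$. Substituting in (6), we obtain
$$(n'-2e^{-\theta})(c\theta e^\theta+P)+(n'-2e^\theta)(-c\theta e^{-\theta}+\bar P)+DQ\equiv0\pmod{p,\ \theta^p}.$$

By Hermite interpolation, the series $\theta^ie^{\gamma\theta}$ with $i\le2k-2$ and $\gamma=0,\pm1$ are independent modulo $(p,\theta^p)$. Thus
$$n'c\theta-2\bar P+Q=0,\qquad n'(P+\bar P)=2Q.$$
The even part of the first equation is $Q=P+\bar P$, so $(n-2k)Q=0$. Its linear term gives $(n-2k)c=0$. Hence $Q=0$, $c=0$ and $P=0$, a contradiction. ∎

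### 4.2. Proof of Theorem 3.2

By Corollary 4.3, we may choose a component $H$ of some $H_x$ containing a free long line.

*Step 1: The long lines through a very general point $z\in H$ sweep out the image of a finite morphism $\mathbb P^{m-1}\to H$, along which $L=\mathcal O(1)$ and $c(E^\flat)=1+L$.*

These lines form a smooth projective variety $Y$ of dimension $m-2$. The map $\tau$ sends them isomorphically to lines of a projective space, and it is a local embedding at $z$. So they are determined by their tangents at $z$, and their normal bundles have only summands $\mathcal O$ and $\mathcal O(1)$.

The tangent map therefore embeds $Y$ in $\mathbb P^{n-3}$ with codimension $k-1$. In particular, $Y$ is connected. Let $\theta$ be its hyperplane class, and put $F=N_{Y/\mathbb P^{n-3}}(-1)$ and $\nu=\mathrm{ch}(F)$. Then $\mathrm{ch}(T_Y)=(n-2-\nu)e^\theta-1$, and two applications of Lemma 2.2 give
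$$\mathrm{ch}(T_X)^{\flat\flat}=N+n(e^\theta-1)-(e^\theta+e^{-\theta}-2)\nu.$$

By (F5), the inclusion $\mathbb P^d\subset\mathbb P^{n-3}$, with $d=\lfloor n/2\rfloor-k$, is homotopic to a map into $Y$. This map is an isomorphism on cohomology in degrees at most $2k$. Pulling back (2) along it gives (6), so Lemma 4.4 yields $c(E^{\flat\flat})=1+\theta$ and $c(F)=1$.

Thus $-K_Y=(m-1)\theta$, and $Y\simeq\mathbb P^{m-2}$ by (F2). The universal line over $Y$ is then the blowup of $\mathbb P^{m-1}$ at a point, which proves the assertion.

*Step 2: $(H,L)\simeq(\mathbb P^{k-1}\times\mathbb P^{m-1},\mathcal O(1,1))$.*

If $a$ were not nef, (3) and the cone theorem would give a rational curve $\lambda$ with $mL\cdot\lambda<-K_H\cdot\lambda\le n-1$. This would be a line with $a\cdot\lambda<0$, which is impossible. By the basepoint-free theorem, $a$ descends to an ample line bundle along a contraction $f:H\to B$.

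Long lines are contracted, so a general fiber $\Phi$ has positive dimension. It satisfies $-K_\Phi=mL$, hence $\rho_\Phi=1$ by (F3). The image of the $\mathbb P^{m-1}$ of Step 1 is saturated in $\Phi$: through its general point it contains an $(m-2)$-dimensional family of long lines, and so all of them. By Lemma 2.1 and (F2), $\Phi\simeq\mathbb P^{m-1}$. Thus $\dim B=k-1$.

Let $B'\subset B$ be a general complete intersection curve. By (F1), $f^{-1}(B')=\mathbb P(\mathcal E)$, with tautological class $L$. Let $\epsilon$ be the class of a fiber, and put
$$\delta=\deg\mathcal E,\qquad\kappa=-K_B\cdot B',\qquad a_0=a\cdot B'.$$
On $\mathbb P(\mathcal E)$ we have $\mathrm{ch}(T_H)=(m-\delta\epsilon)e^L+k-2+\kappa\epsilon$. In particular, (3) gives $\delta-\kappa=(n-2k)a_0$.

The bundle $E^\flat$ has rank $k$, and its total Chern class on a fiber is $1+L$. Hence
$$s^\flat=e^L+k-1+\epsilon(\alpha e^L+P(L)),\qquad\deg P\le k-2,\quad P(0)=-\alpha.$$
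Comparing the coefficients of $\epsilon$ in (2) by means of Lemma 2.2, we get, modulo $L^{m-1}$,
$$(n'-2e^{-L})(\alpha e^L+P(L))-(n'-2e^L)(\alpha e^{-L}+P(-L))\equiv(\kappa-\delta)(e^L-e^{-L}).$$
Since $m-1\ge3(k-1)$, we may equate the coefficients of $e^L$. This gives $n'\alpha+2P(-L)=\kappa-\delta$. So $P$ is constant and $\alpha=-a_0$, that is, $c(E^\flat)=1+L+La$.

On the universal line over $\mathbb P(\mathcal E)$ we then have $c(E)=1+\zeta+\zeta a$. The relation $\sigma_{m+1}=0$ becomes
$$0=\zeta^{m+1}-m\zeta^ma=\delta-ma_0.$$
Thus $\kappa=ka_0$, and (F2) gives $(B,a)\simeq(\mathbb P^{k-1},\mathcal O(1))$.

We may now take $B'$ to be a general line. Then $\mathcal E$ is ample of rank and degree $m$, so $\mathcal E\simeq\mathcal O(1)^m$. Its minimal sections give lines of length $k$ covering $H$, and (F4) applies.

*Step 3: Construction of a family of linear spaces.*

We do not yet know that $H_x$ is connected, so let $U\to X'\to X$ be the Stein factorization of $\mathrm{ev}$. Products of projective spaces are locally rigid. So the general fiber of $U\to X'$ is $\mathbb P^{k-1}\times\mathbb P^{m-1}$.

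Each $\mathbb P^{m-1}$ in such a fiber gives a finite morphism $\mathbb P^m\to X$, birational onto its image, along which $h=\mathcal O(1)$ and $c(E)=1+h$. Let $\mathcal A$ be the normalization of the closure of these images in the Chow variety. By (F1), its normalized universal family is a $\mathbb P^m$-bundle $\mathcal P=\mathbb P(\mathcal W)\to\mathcal A$, with tautological class $h$.

Let $\widetilde U\to\mathcal P$ be the $\mathbb P^{m-1}$-bundle of pointed lines in its fibers. A general line of $M$ lies in exactly one member of $\mathcal A$, so the natural map $\widetilde U\to U$ is birational. Hence $\mathcal P\to X$ factors through $X'$, with general fiber $\mathbb P^{k-1}$. On the lines of this fiber, $\mathcal W$ has degree $m$.

We claim that $\mathcal W$ has degree $\delta>m/2$ on every rational curve contracted by $\mathcal P\to X$. On the normalization of such a curve, write $\mathcal W=\bigoplus_{i=0}^m\mathcal O(w_i)$. Here $w_i\ge0$, and $\delta=h^{m+1}>0$ because the curve is not contracted in $\mathcal A$.

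If $\delta\le m/2$, at least $k$ of the $w_i$ vanish. The scroll over the curve then contains a $\mathbb P^1\times\mathbb P^{k-1}$ whose first factor is contracted in $X$. Restricting to it shows that no $c_i$, $i\le k$, has a term involving the fiber class. So $c(E)=1+h$ on the whole scroll, and $0=\sigma_{m+1}=\delta$. This contradiction proves the claim.

*Step 4: Propagation of smoothness.*

Call $y\in X'$ *good* if $\mathcal P\to X$ is smooth at some point over $y$. General points are good. We show that near a good point $X'\to X$ is étale, $\mathcal P\to X'$ is a $\mathbb P^{k-1}$-bundle, and $\widetilde U\to U$ is an isomorphism.

The first assertion holds because $X'$ is normal and $X'\to X$ has a local section through $y$. For the second we follow [HN, §3]. On an étale neighborhood $T$ of $y$, choose a section of $\mathcal P_T\to T$ inside the smooth locus, and consider the lines of the general fibers through this section.

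By Step 3, these lines cannot degenerate to reducible or multiple cycles. So they form a normal family $\mathcal L$, proper over $T$, whose universal $\mathbb P^1$-bundle maps birationally onto $\mathcal P_T$. Each fiber of $\mathcal P_T$ is then a union of irreducible curves through a smooth point. Hence it is irreducible of dimension $k-1$.

By bend-and-break, $\mathcal L\to T$ is equidimensional. The cotangent line at the marked point is relatively ample, as in §2.1, so $\mathcal L$ is a $\mathbb P^{k-2}$-bundle by (F1). Contracting the marked section gives a $\mathbb P^{k-1}$-bundle mapping finitely and birationally onto $\mathcal P_T$. This map is an isomorphism, since $\mathcal P_T$ is normal.

Now $\widetilde U_T\to T$ is smooth, so all lines parametrized by $U_T$ are free, and $U_T\to T$ is smooth too. The exceptional locus of $\widetilde U_T\to U_T$ is therefore a divisor. It misses the general fiber, so it is a union of fibers. But the map is generically finite on each fiber, so the exceptional locus is empty.

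It follows that *every line through a good point consists of good points*. Indeed, such a line is free and lifts to a fiber of $\mathcal P\to\mathcal A$. The map $\widetilde U\to U$ is a base change of the map on unpointed lines, so it is a local isomorphism along the whole line. Thus $\widetilde U\to X$, and with it $\mathcal P\to X$, is smooth along the line.

*Step 5: Two projective bundle structures.*

By [Ko, IV.4.16], a general class $\Lambda\subset X'$ of points connected by chains of lines is a fiber of a proper morphism defined on an open subset. By Step 4 it consists of good points, so it is a projective manifold. It is connected by an irreducible unsplit family, hence $\rho_\Lambda=1$ by [Ko, IV.3.13.3].

Its preimage $\mathcal P_\Lambda$ is a $\mathbb P^{k-1}$-bundle over $\Lambda$, so it has Picard number two. It is also a union of fibers of $\mathcal P\to\mathcal A$, and so a $\mathbb P^m$-bundle over its image. We check that the two structures are mutually uniform.

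On a line in a fiber over $\Lambda$, the bundle $\mathcal W$ is an extension of $\mathcal O$ by a bundle $\mathcal E$ of rank and degree $m$. The tautological class of $\mathcal E$ is $\psi$, which is ample since $\widetilde U=U$ over $\Lambda$. Hence $\mathcal W$ restricts to $\mathcal O\oplus\mathcal O(1)^m$.

Along a line in a fiber over $\mathcal A$, freeness gives $T_{U/X}\simeq\mathcal O(-1)^{n-2}$, while $T_{\widetilde U/\mathcal P}\simeq\mathcal O(-1)^{m-1}$. The pulled-back $\mathbb P^{k-1}$-bundle thus has a section with normal bundle $\mathcal O(-1)^{k-1}$, which determines it.

By Theorem 2.3, $\mathcal P_\Lambda$ is rational homogeneous, and so is $\Lambda$. The lines of $\Lambda$ through a point form $\mathbb P^{k-1}\times\mathbb P^{m-1}$, polarized by $\mathcal O(1,1)$. By the description of lines on homogeneous varieties in [LM], the only such variety of Picard number one is $\mathrm{Gr}(k,n)$.

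Hence $\dim\Lambda=N$ and $\Lambda=X'$. The map $X'\to X$ is now étale, and $X$ is simply connected. So $X\simeq\mathrm{Gr}(k,n)$. ∎

## 5. Applications

Together with Lemma 3.3, the Main Theorem gives the analogue of Brieskorn's theorem.

**Theorem 5.1.** *Under Assumption 3.1, let $X$ be a compact Kähler manifold homeomorphic to $\mathrm{Gr}(k,n)$. Then either $X\simeq\mathrm{Gr}(k,n)$, or $k(n-k)$ is even and $K_X$ is $n$ times the ample generator of $\mathrm{Pic}(X)$. In particular, if $k$ is odd and $n$ is even, then $X\simeq\mathrm{Gr}(k,n)$.*

As for even-dimensional quadrics, we do not know whether the second alternative occurs.

**Corollary 5.2.** *Under Assumption 3.1, a compact Kähler manifold which is symplectically deformation equivalent to $\mathrm{Gr}(k,n)$ is isomorphic to it.*

*Proof.* Since $b_2=1$, the first Chern class remains a positive multiple of the symplectic class along the deformation. So the manifold is Fano, and Theorem 3.2 applies. ∎
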